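\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the free boundary in the Bingham problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a regularity theory for the yield surfaces that bound the plug and the stagnant zones of a Bingham fluid in a pipe. In any dimension they are almost minimal surfaces, and they are analytic near flat points. In the plane they are $C^{1,1}$ and piecewise analytic. In a convex pipe the whole boundary of the plug is analytic.
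\end{abstract}

\maketitle

\section{Introduction}

The velocity $V$ of a Bingham fluid in steady motion along a pipe of cross section $\Omega$ minimizes the energy
\begin{equation}\label{mos}
\int_\Omega |\nabla V|+\frac12|\nabla V|^2-fV\,dx,\qquad V\in H^1_0(\Omega),
\end{equation}
where the constant $f>0$ is the pressure drop. The integrand has a corner at $\nabla V=0$, and this forces $V$ to be constant on sets of positive measure. The set where $V$ is maximal moves as a rigid {\it plug}, while the set where $V=0$ forms the {\it stagnant zones}. Their boundaries are free boundaries, known as {\it yield surfaces}.

The study of \eqref{mos} was started in the 1960s by Mosolov and Miasnikov \cite{MM1,MM2}, who proved that rigid zones exist and found geometric restrictions on them. It then became a model problem for variational inequalities, see Duvaut and Lions \cite{DL}. The $H^2$ regularity of $V$ is due to Brezis \cite{B}. For the continuity of $\nabla V$ we refer to Fuchs and Seregin \cite{FS} in the plane, to Giga and Tsubouchi \cite{GiT} for convex solutions, and to Tsubouchi \cite{T} in general. The regularity of the yield surface itself has, to our knowledge, remained open, even for a convex $\Omega\subset\R^2$.

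Our approach to this question comes from the work of De Silva and Savin \cite{DS}. Following Alt and Phillips \cite{AP}, they replace the solution of a semilinear problem by the power $w$ that grows linearly from the free boundary. They then treat the resulting equation $\Delta w=h(\nabla w)/w$ as a one-phase problem, in which the free boundary condition is the vanishing of the numerator. Flat solutions are improved by compactness, as in \cite{D}, with a degenerate linear equation in the limit.

Near the plug we take $u=\max V-V$ and $w=\sqrt{2u}$. If $H$ is the mean curvature of the level sets, we find
\begin{equation}\label{weq}
\Delta w=\frac{f-H-|\nabla w|^2}{w}\quad\mbox{where }\nabla w\ne0,\qquad |\nabla w|^2=f-H\quad\mbox{on }\p\{w>0\}.
\end{equation}
This has the form considered in \cite{DS}, except that the numerator is of second order. A similar free boundary condition occurs for harmonic functions in \cite{ACKS}. The curvature term has three consequences. The equation is singular at the critical points of $w$. The natural scale is a box of width $r$ and height $r^2$. Finally, non-degeneracy can fail: for $n=2$ and $f=1$, the radial function with
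\begin{equation}\label{ex}
u=0\quad\mbox{for }r\le1,\qquad u'(r)=\frac{(r-1)^2}{2r}\quad\mbox{for }r\ge1,
\end{equation}
is a solution in $\{x_2>0\}$ with cubic growth. We show that in the plane such degeneracy occurs only along arcs of curvature $f$.

\subsection{Set-up and definitions.} Let $n\ge2$ and $f\in\R$. A {\it solution} in an open subset of $\R^n$ is a local minimizer of $\int|\nabla u|+\frac12|\nabla u|^2+fu$. Equivalently, $u\in H^1_{loc}$ and there is a vector field $\sigma$ with
\begin{equation}\label{sigma}
\dv\sigma=f,\qquad|\sigma-\nabla u|\le1,\qquad(\sigma-\nabla u)\cdot\nabla u=|\nabla u|.
\end{equation}
In \eqref{ex} one takes $\sigma=(x_1,\sqrt{1-x_1^2})$ inside the disk. We use the following known facts.

\smallskip
(P1) Solutions belong to $W^{2,2}_{loc}$, by difference quotients, and to $C^1$, by \cite{T}. Hence they are analytic in $\{\nabla u\neq0\}$, where
$$\Delta u+H=f,\qquad H:=\dv\nu,\qquad\nu:=\nabla u/|\nabla u|.$$

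(P2) The difference of two solutions satisfies the weak maximum principle, because $(\sigma_1-\sigma_2)\cdot\nabla(u_1-u_2)\ge|\nabla(u_1-u_2)|^2$. By (P1), so does each directional derivative $u_e$.

(P3) If $n=2$, the critical values of $u$ form a null set. This holds for every function of class $C^1\cap W^{2,1}_{loc}$ in the plane \cite{BKK}.
\smallskip

From now on $u\ge0$. This covers a neighborhood of any local maximum of $V$ and, after changing the sign of $f$, of any local minimum. We do not treat rigid zones at saddle levels. Set
$$w:=\sqrt{2u},\qquad E:=\{u>0\},\qquad\Gamma:=\p E,$$
with the boundary taken relative to the domain. On $\Gamma$, $\nu$ denotes the normal pointing into $E$, and $H=\dv\nu$ the mean curvature.

\begin{defn}
A point $x_0\in\Gamma$ is {\it regular} if $w=\psi^+$ near $x_0$, with $\psi$ real analytic and $\nabla\psi(x_0)\ne0$. The relatively open set of regular points is denoted by $\Gamma_{reg}$.
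\end{defn}

\subsection{Main results.} In the first three theorems $u\geq0$ is a bounded solution in $B_1\subset\R^n$. The constant $C$ depends only on $n$, $f$ and $\sup u$.

\begin{thm}[Lipschitz regularity]\label{T1}
We have $|\nabla u|^2\le Cu$ in $B_{1/2}$. Thus $w$ is locally Lipschitz.
\end{thm}

\begin{thm}[Bounded mean curvature]\label{T2}
The set $E$ has locally finite perimeter, and
$$\Per(E;B_{1/2})\le\Per(E';B_{1/2})+C|E\triangle E'|\qquad\mbox{if }E\triangle E'\Subset B_{1/2}.$$
Outside a closed set of Hausdorff dimension at most $n-8$, which is empty if $n\le7$, $\Gamma$ is a hypersurface of class $W^{2,p}$ for all $p<\infty$, with $E$ on one side. Moreover $-C\le H\le f$ almost everywhere on $\Gamma\cap B_{1/2}$.
\end{thm}

\begin{thm}[Flatness implies analyticity]\label{T3}
Let $0\in\Gamma$, let $q(x')=\frac12x'\cdot Mx'$, and suppose that $|M|\le\Lambda$, $\Lambda^{-1}\le\kappa\le\Lambda$ and $\kappa^2=f+\tr M$. There is $\eps_0(n,\Lambda)>0$ such that, if for some $r\le\eps_0$
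\begin{equation}\label{flat}
\kappa(x_n-q-\eps_0r^2)^+\le w\le\kappa(x_n-q+\eps_0r^2)^+
\end{equation}
in the box $Q:=\{|x'|<r,\ |x_n-q|<r^2\}$, then $0\in\Gamma_{reg}$.
\end{thm}

In the physical dimension we describe the whole free boundary, with no flatness or non-degeneracy assumption.

\begin{thm}[Structure in the plane]\label{T4}
Let $u\ge0$ be a solution in an open subset of $\R^2$. Then $\Gamma$ is a $C^{1,1}$ curve, and it is analytic outside a locally finite set of points. More precisely, the components of $\Gamma\setminus\Gamma_{reg}$ form a locally finite family of nontrivial arcs of constant curvature $f$. Such a component can be compact only if $f\ne0$ and it contains a half circle.
\end{thm}

\begin{thm}[Convex pipes]\label{T5}
Let $\Omega\subset\R^2$ be bounded, open and convex, and suppose that the minimizer $V$ of \eqref{mos} is not identically zero. Then the plug $\{V=\max V\}$ has finitely many components. Each of them is convex, and all its boundary points are regular. In particular the boundary of the plug is analytic, and $V$ is analytic up to it from the fluid side.
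\end{thm}

Besides the scheme of \cite{DS}, we borrow the hodograph transform of Kinderlehrer and Nirenberg \cite{KN}, in a multivalued form as in \cite{DFS}, and the classical device of viewing a Bessel operator as a radial Laplacian \cite{W}. In the plane, the leading part of our hodograph equation is the Lagrangian equation of a one-dimensional mean field game. The free boundary of that problem was studied, for non-degenerate data, in \cite{CMP,Mu}.

Theorems \ref{T1} and \ref{T2} are proved in Sections 2 and 3. Sections 4 and 5 contain the proof of Theorem \ref{T3}. Section 6 deals with Theorem \ref{T4}, and Section 7 with convex pipes.

\section{Lipschitz regularity}

In this section we prove Theorem \ref{T1} by the Bernstein method. In $\{\nabla u\ne0\}$ set
$$\mu:=|\nabla u|,\qquad\Pi:=I-\nu\otimes\nu,\qquad a:=I+\Pi/\mu,\qquad\cL:=\dv(a\nabla\,\cdot\,).$$
Differentiating the equation gives $\cL u_e=0$ for all $e$. Therefore
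\begin{equation}\label{kato}
\cL\mu=\frac{|\Pi D^2u|^2}{\mu}+\frac{|\Pi D^2u\,\Pi|^2}{\mu^2}\ge\mu|\nabla\nu|^2+\frac{H^2}{n-1}.
\end{equation}
Also $a\nabla u=\nabla u$ and $\p_\nu\nu=\Pi\nabla\mu/\mu$, so that for any smooth $\eta$
\begin{equation}\label{Leta}
\cL\eta=\Delta\eta+\frac{\tr(\Pi D^2\eta)-H\eta_\nu}{\mu}-\frac{2\,\Pi\nabla\mu\cdot\nabla\eta}{\mu^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $S=1+\sup u$ and $0<\eps<1$. In $B_{3/4}$ define
$$\Theta(u)=u+\eps-\frac{(u+\eps)^{3/2}}{3\sqrt S},\qquad\varphi=\sqrt\Theta,\qquad\eta=\Big(\frac9{16}-|x|^2\Big)^{-1}.$$
With constants independent of $\eps$, we have
$$\tfrac12\le\Theta'\le1,\quad\varphi\,\Theta''\le-c,\quad\eta\ge1,\quad|\nabla\eta|\le C\eta^2,\quad|D^2\eta|\le C\eta^3.$$
It suffices to bound $N:=\max\mu/(\varphi\eta)$, which we may assume positive. At a maximum point $u$ is smooth, and
$$\frac{\nabla\mu}\mu=\frac{\varphi'}{\varphi}\nabla u+\frac{\nabla\eta}\eta,\qquad\cL\mu\le\mu\,\frac{\cL(\varphi\eta)}{\varphi\eta}.$$
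Using $\Delta u=\mu_\nu+\mu H$ and $\mu^2/\Theta=N^2\eta^2$, we compute at this point
$$\mu\,\frac{\cL(\varphi\eta)}{\varphi\eta}=\frac{N^2\eta^2}2\Big(\mu\Theta''+\Theta'\big(H+3\frac{\eta_\nu}\eta\big)\Big)+\mu\frac{\cL\eta}\eta.$$
The last term in \eqref{Leta} contributes with a nonpositive sign, hence
$$\mu\,\cL\eta/\eta\le C(1+\mu)\eta^2+C|H|\eta.$$
The equation gives $(1+\mu)H=f-\mu_\nu\le f+C\mu\eta$, and so $H\le C\eta$. Finally $\mu\Theta''\le-cN\eta$ and $\mu\le CN\eta$. In view of \eqref{kato},
$$\frac{H^2}{n-1}+cN^3\eta^3\le C(N^2+N+1)\eta^3+C|H|\eta.$$
The term $C|H|\eta$ is absorbed by Young's inequality, and $N\le C$. We conclude by letting $\eps\to0$.
\end{proof}

\section{Measure theoretic properties of the free boundary}

Here we show that the stress $\sigma$, divided by a Lipschitz function, calibrates $E$.

By Theorem \ref{T1}, $\sigma$ is locally bounded. If $\chi$ is a nondecreasing Lipschitz function of $u$ and $\zeta\ge0$ is a cutoff function, then \eqref{sigma} gives
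\begin{equation}\label{bv}
\int\zeta|\nabla\chi|\le\int\zeta\sigma\cdot\nabla\chi=\int(1-\chi)(f\zeta+\sigma\cdot\nabla\zeta).
\end{equation}
Letting $\chi$ tend to $1_{\{u>t\}}$ we obtain
\begin{equation}\label{per}
\int\zeta\,|D1_{\{u\le t\}}|\le\int_{\{u\le t\}}(f\zeta+\sigma\cdot\nabla\zeta)\qquad\mbox{for all }t\ge0.
\end{equation}
In particular $E$ has locally finite perimeter.

\begin{lem}\label{dens}
If $x_0\in\Gamma$, both $E$ and $\{u=0\}$ have positive measure in every ball around $x_0$.
\end{lem}

\begin{proof}
For the open set $E$ this is clear. For $t>0$ let $m(\rho)=|\{u\le t\}\cap B_\rho(x_0)|$, which is positive for all $\rho>0$. By \eqref{per} and the isoperimetric inequality, $m^{(n-1)/n}\le C(m+m')$ for a.e. small $\rho$. Hence $m(\rho)\ge c\rho^n$ for $\rho\le\rho_0$, with $c$ and $\rho_0$ independent of $t$. Now let $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
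Let $C_0$ be the Lipschitz constant of $w$ in $B_{1/2}$. Since $|\sigma|\le1+C_0w$, the field $Z:=\sigma/(1+C_0w)$ satisfies
$$|Z|\le1,\qquad\dv Z=\frac f{1+C_0w}-\frac{C_0\,\sigma\cdot\nabla w}{(1+C_0w)^2}.$$
Thus $|\dv Z|\le C$, and $\dv Z=f$ a.e. in $\{u=0\}$. For
\begin{equation}\label{chi}
\chi_\delta:=\min\{1,(w/\delta-1)^+\}
\end{equation}
we have $|\nabla\chi_\delta|\le(1+2C_0\delta)Z\cdot\nabla\chi_\delta$. We multiply by a cutoff $\zeta\geq 0$, integrate by parts and let $\delta\to0$. This gives the first of the inequalities
$$\int\zeta|D1_E|\le-\int_E\dv(\zeta Z),\qquad-\int_{E'}\dv(\zeta Z)\le\int\zeta|D1_{E'}|.$$
The second one holds for any set $E'$ of finite perimeter, as one sees by mollifying $Z$. Taking $\zeta=1$ near the closure of $E\triangle E'$ we find
\begin{equation}\label{cal}
\Per(E;B_{1/2})\le\Per(E';B_{1/2})+\int(1_{E'}-1_E)\dv Z,
\end{equation}
which implies the first claim.

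By Lemma \ref{dens}, $\Gamma$ is the support of $|D1_E|$. For a set with this minimality property, the support is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $n-8$, which is empty if $n\le7$ \cite[Theorems 26.5 and 28.1]{Ma}. Lemma \ref{dens} shows that $E$ lies on exactly one side of it. The first variation of \eqref{cal} gives $|H|\le C$ weakly, and $W^{2,p}$ regularity follows from linear theory. If $E'\supset E$, the last term in \eqref{cal} equals $f|E'\setminus E|$, and such variations give $H\le f$.
\end{proof}

\section{Improvement of flatness}

\subsection{The free boundary condition.} For a smooth function $\psi$ with $\nabla\psi\ne0$ let
$$\cN[\psi]:=\psi\Delta\psi+|\nabla\psi|^2+\dv\frac{\nabla\psi}{|\nabla\psi|}-f.$$
The next lemma says that \eqref{weq} holds in the viscosity sense.

\begin{lem}\label{visc}
Let $x_0\in\bar E$, and let $\psi$ be smooth with $\psi(x_0)=w(x_0)$ and $\nabla\psi(x_0)\ne0$.

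a) If $\psi\ge w$ in $\bar E$ near $x_0$, then $\cN[\psi](x_0)\ge0$.

b) If $\psi\le w$ near $x_0$, then $\cN[\psi](x_0)\le0$.
\end{lem}

\begin{proof}
If $x_0\in E$, then $\nabla w(x_0)\ne0$, and $w$ is a smooth solution of the elliptic equation $\cN[w]=0$ nearby. So assume $x_0\in\Gamma$. Fix $\eps>0$, a small $\rho$, and $0<\tau<\eps\rho^2$.

For a), let $\tilde\psi=\psi+\eps|x-x_0|^2-\tau$. Then $u-\frac12(\tilde\psi^+)^2$ is nonpositive on $\p B_\rho(x_0)$, and positive at the points of $E$ close to $x_0$. Let $\Phi$ be the convolution of $\frac12(s^+)^2$ with a narrow Gaussian, so that $\Phi'>0$ and $0\le\Phi''\le1$. The function $u-\Phi(\tilde\psi)$ has an interior maximum in $B_\rho(x_0)$. At that point $\nabla u\ne0$, and the equation gives
$$f\le|\nabla\tilde\psi|^2+\Phi'(\tilde\psi)\Delta\tilde\psi+\dv\frac{\nabla\tilde\psi}{|\nabla\tilde\psi|},\qquad\Phi'(\tilde\psi)=O(\rho).$$
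We let $\rho\to0$ and then $\eps\to0$.

For b), let $\tilde\psi=\psi-\eps|x-x_0|^2+\tau$. Then $\frac12(\tilde\psi^+)^2-u$ has a positive interior maximum. There $\tilde\psi>0$ and $\nabla u\ne0$, so $\cN[\tilde\psi]\le0$. We conclude in the same way.
\end{proof}

\subsection{The hodograph transform.} In the rest of this section and in the next one we assume the hypotheses of Theorem \ref{T3}. Constants that depend only on $n$ and $\Lambda$ are called universal.

We do not know yet that $w$ is monotone. For $|x'|<r$ and $0\le z\le\kappa r^2/2$ we therefore define two inverses,
\begin{align*}
X^+(x',z)&:=\max\{x_n:\ (x',x_n)\in Q,\ w(x',x_n)\le z\},\\
X^-(x',z)&:=\min\{x_n:\ (x',x_n)\in Q\cap\bar E,\ w(x',x_n)\ge z\}.
\end{align*}
By \eqref{flat} they are well defined, and
\begin{equation}\label{flatX}
X^-\le X^+,\qquad|X^\pm-q-z/\kappa|\le\eps_0r^2.
\end{equation}
The points $(x',X^\pm)$ belong to $\bar E\cap\{w=z\}$. Moreover $X^+$ is upper semicontinuous and $X^-$ is lower semicontinuous.

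Let $X(x',z)$ be smooth with $X_z>0$, and define $\psi$ by $X(x',\psi(x))=x_n$. Then $-\cN[\psi]$ is equal to
\begin{equation}\label{F}
\cF[X]:=f+\dv\frac{\nabla X}{\sqrt W}+W\Big(\frac{zX_{zz}}{X_z^3}-\frac1{X_z^2}\Big)+\frac{z\Delta X}{X_z}-\frac{2z\,\nabla X\cdot\nabla X_z}{X_z^2}.
\end{equation}
Here $W:=1+|\nabla X|^2$, and $\nabla$, $\dv$, $\Delta$ act in $x'$. If $X$ touches $X^+$ from above, then $\psi\le w$ near the corresponding point. If $X$ touches $X^-$ from below, then $\psi\ge w$ in $\bar E$ near that point. Thus Lemma \ref{visc} gives
\begin{equation}\label{viscX}
\begin{aligned}
&\cF[X]\ge0\quad\mbox{at local maxima of }X^+-X,\\
&\cF[X]\le0\quad\mbox{at local minima of }X^--X,
\end{aligned}
\end{equation}
including those on $\{z=0\}$.

We approximate $X^\pm$ in the cylinders $\cC_s:=\{|x'|<s,\ 0\le z<s^2\}$ by polynomials
\begin{equation}\label{poly}
\pi=c+b\cdot x'+\tfrac12x'\cdot Bx'+kz.
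\end{equation}
We call $\pi$ {\it admissible} if $\cF[\pi](0)=0$, $k>0$, and $|b|,|B|,k,k^{-1}\le2\Lambda$. In this case, if $s\le\eps^2$ and $\phi(\xi,z)$ is bounded in $C^2$, then \eqref{F} gives
\begin{equation}\label{exp}
\cF\big[\pi+\eps s^2\phi(\cdot/s,\cdot/s^2)\big](s\xi,s^2z)=\eps L\phi(\xi,z)+O(\eps^2)\quad\mbox{in }\cC_1,
\end{equation}
where, with $W_0=1+|b|^2$,
$$L\phi:=\frac1{\sqrt{W_0}}\Big(\delta_{ij}-\frac{b_ib_j}{W_0}\Big)\phi_{ij}+\frac{W_0}{k^3}(z\phi_{zz}+2\phi_z).$$

\subsection{The linearized problem.} As in \cite{DS} when the singular drift is strong, boundedness takes the place of a boundary condition.

\begin{lem}\label{lin}
If $L\phi=0$ and $|\phi|\le1$ in $\cC_1\cap\{z>0\}$, then $\phi$ extends analytically across $\{z=0\}$. There is a polynomial $P$ of the form \eqref{poly}, with universally bounded coefficients, such that $LP=0$ and $|\phi-P|\le C\rho^3$ in $\cC_\rho$ for all $\rho\le1/2$.
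\end{lem}

\begin{proof}
For $z=|y|^2$ with $y\in\R^4$ we have $z\p_{zz}+2\p_z=\frac14\Delta_y$. Hence $\phi(\xi,|y|^2)$ is a bounded solution of a constant coefficient elliptic equation outside $\{y=0\}$. This set has codimension four, so it is removable. The extension is analytic and radial in $y$, and we take its Taylor polynomial of degree two.
\end{proof}

\begin{prop}\label{iof}
There are universal $\rho,\eps_1,C>0$ with the following property. Let $\pi$ be admissible, $\eps\le\eps_1$, $s\le\eps^2$, and assume that
$$\phi^\pm(\xi,z):=\frac{(X^\pm-\pi)(s\xi,s^2z)}{\eps s^2}$$
are defined and satisfy $|\phi^\pm|\le1$ in $\cC_1$. Then:

a) in $\{|\xi|\le\frac12,\ \frac{\rho^2}4\le z\le\frac12\}$ we have $\phi^+=\phi^-$ and $\|\phi^\pm\|_{C^3}\le C$;

b) there is $\pi'$ of the form \eqref{poly} with $\cF[\pi'](0)=0$ and
$$|\pi'-\pi|\le C\eps s^2\quad\mbox{in }\cC_s,\qquad|X^\pm-\pi'|\le\rho^{1/2}\eps\,(\rho s)^2\quad\mbox{in }\cC_{\rho s}.$$
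\end{prop}

\begin{proof}
{\it Step 1. Interior estimates.} We use the small perturbation theorem of Savin \cite[Theorem 1.1]{S}. It concerns an equation $G(D^2v,\nabla v,v,x)=0$ which has the solution $v=0$, is elliptic for small $|v|,|\nabla v|$, and is $C^2$ and uniformly elliptic when $|D^2v|$ is small as well. It states that viscosity solutions with sufficiently small $L^\infty$ norm are small in $C^{2,\alpha}$ in the interior.

Set $\tilde w(\xi,t):=s^{-2}w(s\xi,\pi(s\xi,s^2t))$, and fix a ball compactly contained in $\{|\xi|<1,\ 0<t<1\}$. For small $\eps$, the definition of $X^\pm$ gives $|\tilde w-t|\le C\eps$ in this ball. The function $\tilde w$ is $C^1$ there. Wherever $\nabla\tilde w$ is close to $e_n$, it is smooth and solves the quasilinear equation obtained from $\cN[w]=0$. In the variables $(\xi,t)$ the coefficients are smooth uniformly as $s\to0$, and the equation is uniformly elliptic, as one reads from \eqref{F} and \eqref{exp}.

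The function $t$ solves this equation up to the error $\cF[\pi](s\xi,s^2t)$, which is $O(s)$ together with all its derivatives. By the implicit function theorem there is an exact solution $t+O(s)$ in the ball. We apply \cite{S} to its difference with $\tilde w$, and then the Schauder estimates. We obtain $\|\tilde w-t\|_{C^4}\le C\eps$ in a smaller ball.

We now invert $\tilde w$ in $t$. On any given compact subset of $\cC_1\cap\{z>0\}$, and for small $\eps$, we find that $\phi^+=\phi^-$, with $C^4$ norm bounded independently of $\eps$. This proves a), once $\rho$ is fixed.

\smallskip
{\it Step 2. Convergence up to $\{z=0\}$.} Fix $\rho\le1/2$ so that $C\rho^3\le\frac12\rho^{5/2}$ in Lemma \ref{lin}. Suppose that b) fails for a sequence of solutions with $\eps_j\to0$. Along a subsequence the operators $L$ converge. By Step 1 and \eqref{exp} we may also assume that $\phi_j^\pm\to\phi$ locally uniformly in $\{z>0\}$, with $L\phi=0$. We extend $\phi$ by Lemma \ref{lin}, and claim that the convergence is uniform in $\cC_{1/2}$.

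Let $\phi^*$ be the upper relaxed limit of $\phi_j^+$. It is upper semicontinuous, and equal to $\phi$ for $z>0$. Suppose $\phi^*>\phi$ at some $(\xi_0,0)$ with $|\xi_0|\le\frac12$. For large $A$, the function $\phi^*-\phi-A|\xi-\xi_0|^2$ has a positive local maximum at a point $(\xi_1,0)$ with $|\xi_1|<\frac34$, and it is nonpositive for $z>0$. Hence for every $N$, setting
$$\Psi:=\phi+A|\xi-\xi_0|^2+|\xi-\xi_1|^2-Nz,$$
the difference $\phi^*-\Psi$ has a strict local maximum at $(\xi_1,0)$. Along a subsequence, $\phi_j^+-\Psi$ then has local maxima converging to this point. From \eqref{viscX} and \eqref{exp} we get $L\Psi(\xi_1,0)\ge0$, which is false for large $N$. Thus $\phi^*\le\phi$. In the same way the lower relaxed limit of $\phi_j^-$ is at least $\phi$. Since $\phi_j^-\le\phi_j^+$, the claim follows.

\smallskip
{\it Step 3. Conclusion.} Let $P$ be given by Lemma \ref{lin}, and set $\pi_j'=\pi_j+\eps_js_j^2P(x'/s_j,z/s_j^2)$. By \eqref{exp}, $\cF[\pi'_j](0)=o(\eps_j)$. The derivative of $\cF[\pi](0)$ with respect to $k$ is $2W_0/k^3$, so we can achieve $\cF[\pi'_j](0)=0$ by changing the coefficient of $z$ by $o(\eps_j)$. By Step 2, b) then holds for large $j$, a contradiction.
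\end{proof}

\section{Analyticity}

In this section we show that the substitution $z=|y|^2$ of Lemma \ref{lin} also removes the degeneracy of the nonlinear equation.

\begin{proof}[Proof of Theorem \ref{T3}]
Fix a small universal $\eps$, and take $\eps_0$ much smaller than $\eps^2$. For each $|x_0'|\le r/2$ there is $k=\kappa^{-1}+O(r)$ such that $q+kz$ is admissible with $x_0'$ as the origin. By \eqref{flatX}, Proposition \ref{iof} applies at $x_0'$ with $s=cr$, for a universal $c$. It can be iterated with $s_i=\rho^is$ and $\rho^{i/2}\eps$ in place of $s$ and $\eps$. Indeed, the inequality $s\le\eps^2$ is preserved, and the total change of $b$, $B$, $k$ is at most $C\eps$.

It follows that $X^+=X^-=:X$ near the origin, and that $X$ is continuous, with $X(0)=0$. For $z>0$ it is smooth and satisfies $X_z\ge c$ and $\cF[X]=0$. Set
$$\hat X(x',y):=X(x',|y|^2),\qquad y\in\R^4.$$
The polynomials \eqref{poly} are quadratic in $(x',y)$. So part a) of Proposition \ref{iof}, at the scale $s_i\sim|y|$, gives $|D^3\hat X|\le C(r)|y|^{-1/2}$. Therefore $\hat X\in C^{2,1/2}$ near the origin.

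We claim that $\hat X$ solves an analytic elliptic equation. Let $m:=\frac14\Delta_y\hat X$, $T:=D_y^2\hat X-mI$ and $\delta:=4zX_{zz}$. For $y\ne0$,
$$X_z=\frac m2-\frac\delta8,\qquad T=\delta\Big(\frac{y\otimes y}{|y|^2}-\frac I4\Big),$$
and hence
\begin{equation}\label{inv}
\delta^2=\tfrac43\tr T^2,\qquad\delta^3=\tfrac83\tr T^3,\qquad\delta\,y=\tfrac43Ty.
\end{equation}
By symmetry $T=0$ on $\{y=0\}$. The equation $\cF[X]=0$ reads
$$f+\dv\frac{\nabla\hat X}{\sqrt W}+Wg_0+g_1|y|^2\Delta\hat X-g_2\,(y\cdot\nabla_y)\nabla\hat X\cdot\nabla\hat X=0,$$
where
$$g_0=\frac\delta{4X_z^3}-\frac1{X_z^2},\qquad g_1=\frac1{X_z},\qquad g_2=\frac1{X_z^2}.$$
The $g_i$ are analytic functions of $(m,\delta)$ near $(m(0),0)$. We can write them as
$$g_i=\alpha_i(m,\delta^2)+\delta^3\beta_i(m,\delta^2)+\delta\gamma_i(m),$$
with $\alpha_i,\beta_i,\gamma_i$ analytic. The key point is that
$$\gamma_0=\p_\delta g_0|_{\delta=0}=\frac1{4X_z^3}-\frac18\cdot\frac2{X_z^3}=0,$$
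while $g_1$ and $g_2$ appear multiplied by $y$. So \eqref{inv} allows us to eliminate $\delta$. We obtain an equation $G(D^2\hat X,D\hat X,y)=0$, with $G$ analytic near the values taken at the origin. By continuity it also holds on $\{y=0\}$.

The principal part of the linearization at the origin is
$$\frac1{\sqrt W}\Big(\delta_{ij}-\frac{X_iX_j}W\Big)\p_{ij}+\frac W{4X_z^3}\Delta_y,$$
which is elliptic. A $C^{2,\alpha}$ solution of an analytic elliptic equation is analytic \cite{Mo}. Thus $\hat X$ is analytic, and since it is radial in $y$, $X$ is analytic in $(x',z)$, with $X_z(0)>0$.

Let $\psi$ be the inverse of $X$ in the last variable. By the definition of $X^\pm$, near the origin we have $w=\psi$ in $\bar E$ and $\psi\le0$ outside $E$. Hence $w=\psi^+$.
\end{proof}

\section{The free boundary in the plane}

In this section $n=2$, and $\Gamma$ is a $C^{1,1}$ curve by Theorem \ref{T2}. We show first that almost every point with $H<f$ is regular. Then we show that regularity spreads to the arc between two regular points. Constants may now depend on the solution.

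\subsection{Existence of regular points.}

\begin{lem}\label{energy}
The measure $\mathfrak m:=1_E\,w|D^2w|^2dx$ is locally finite, also near $\Gamma$.
\end{lem}

\begin{proof}
Let $v=|\nabla w|$, which is locally bounded. We have $D^2w=0$ a.e. in $E\cap\{v=0\}$. In $E\cap\{v>0\}$ we have $\mu=wv$ and
$$|D^2w|^2=|\nabla v|^2+v^2|\nabla\nu|^2,\qquad a\nabla\mu=w\,a\nabla v+v^2\nu.$$
Let $\eta=\zeta\chi_\delta$, with $0\le\zeta\le1$ a cutoff function and $\chi_\delta$ as in \eqref{chi}. For $k>0$ the function $(v-k)^+\eta^2$ has compact support in $\{\nabla u\ne0\}$. We multiply $\cL\mu$ by it and integrate by parts. With $p(v):=\frac13(v^3-k^3)^+\le C(v-k)^+$, we obtain
\begin{align*}
I&:=\int_{\{v>k\}}\eta^2\big((v-k)\cL\mu+w\,a\nabla v\cdot\nabla v\big)\\
&=\int p(v)\dv(\eta^2\nu)-\int(v-k)^+(w\,a\nabla v+v^2\nu)\cdot\nabla\eta^2.
\end{align*}
Since $\dv\nu=H$ and $\cL\mu\ge H^2$, Young's inequality gives
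$$I\le\frac I2+C\int\big(\eta^2+|\nabla\eta|+wv^2\,a\nabla\eta\cdot\nabla\eta\big).$$
We have $wv^2|a|\le C$, $a\nabla\chi_\delta=\nabla\chi_\delta$ and $w|\nabla\chi_\delta|\le C$. So the last integral is at most $C+C\int\zeta|\nabla\chi_\delta|$, which is bounded by \eqref{bv}. Now use \eqref{kato} and $a\nabla v\cdot\nabla v\ge|\nabla v|^2$, and let $k,\delta\to0$.
\end{proof}

By (P3), almost every level set of $w$ is a smooth curve without critical points. Its curvature is $H=f-v^2-w\Delta w$. For open sets $O$ inside a fixed compact set, the coarea formula gives
\begin{equation}\label{levels}
\frac1\delta\int_0^\delta\Big(\int_{\{w=z\}\cap O}(w\Delta w)^2\,d\mathcal H^1\Big)dz\le C\,\mathfrak m(O).
\end{equation}

\begin{prop}\label{ae}
Almost every point of $\Gamma$ at which $H<f$ is regular.
\end{prop}

\begin{proof}
Since $\mathfrak m$ is locally finite and $\mathfrak m(\Gamma)=0$, we have $\mathfrak m(B_r(x_0))=o(r)$ for $\mathcal H^1$-a.e. $x_0\in\Gamma$. Take such a point at which $\Gamma$ is twice differentiable, with curvature $H_0<f$. Choose coordinates with $x_0=0$ and $\nu(0)=e_2$, and set
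$$q(x_1)=-\tfrac12H_0x_1^2,\qquad\kappa=\sqrt{f-H_0},\qquad w_r(\xi,t)=r^{-2}w(r\xi,q(r\xi)+r^2t).$$
We work in $\{|\xi|\le2,\ |t|\le2\}$. The free boundary of $w_r$ is a graph that converges uniformly to $\{t=0\}$, and $|\p_tw_r|\le C$. By Theorem \ref{T3}, it suffices to show that $w_r\to\kappa t^+$ uniformly along a sequence $r\to0$.

\smallskip
{\it Step 1. Compactness.} Call a value $z$ of $w$ good if it is not critical and the inner integral in \eqref{levels}, with $O=B_{8r}$, is at most $r$. The values in $(0,Cr^2)$ that are not good have measure $o(r^2)$.

Take a point of the box on a good level, and follow the level curve for a length $5r$ in both directions. Along this arc $\int|H|\le Cr$, so the tangent turns by at most $Cr$. The midpoint of the arc has $x_2\le Cr^2$. Its endpoints lie in $E$, so they have $x_2\ge-Cr^2$. Hence the arc has slope $O(r)$. In the variables $(\xi,t)$ it contains a graph over $[-2,2]$ with bounded slope, and therefore
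$$|w_r(\xi,t)-w_r(\xi',t)|\le C|\xi-\xi'|$$
whenever $(\xi,t)$ is on a good level. By the intermediate value theorem on horizontal segments, the same holds for all points with an additional error $o(1)$. So a sequence of $w_r$ converges uniformly to a Lipschitz function $\bar w\geq 0$, which vanishes for $t\le0$.

Moreover $\int w_r(\p_{tt}w_r)^2\le r^{-1}\mathfrak m(B_{8r})\to0$. Hence $\bar w_{tt}=0$ in $\{\bar w>0\}$, and in particular $\bar w$ is convex in $t$.

\smallskip
{\it Step 2. The slope.} Let $|\xi_0|<2$ and $\lambda>0$, and suppose that $\bar w\le\lambda t^+$ near $(\xi_0,0)$. We claim that $\lambda\ge\kappa$. The function
$$(\lambda+\eps)t+\eps(\xi-\xi_0)^2$$
touches $\bar w$ strictly from above in $\{t\ge0\}$. After adding a small constant, it touches $w_r$ from above in the closure of $\{w_r>0\}$. Lemma \ref{visc}, in the original variables, gives
$$(\lambda+\eps)^2+H_0+\frac{2\eps}{\lambda+\eps}-f\ge o(1),$$
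and the claim follows. Likewise, using $(\lambda-\eps)t-\eps(\xi-\xi_0)^2$, we see that $\bar w\ge\lambda t^+$ near $(\xi_0,0)$ implies $\lambda\le\kappa$.

By convexity, $\bar w(\xi,t)\le t\,\bar w(\xi,t_1)/t_1$ for $0\le t\le t_1$. The first claim and the continuity of $\bar w$ then give $\bar w(\xi_0,t_1)\ge\kappa t_1$. Thus $\bar w>0$ for $t>0$, and so $\bar w=\lambda(\xi)t^+$ with $\lambda\ge\kappa$ continuous. The second claim gives $\lambda\equiv\kappa$.
\end{proof}

\subsection{Propagation of regularity.}

\begin{prop}\label{prop}
Let $\gamma\subset\Gamma$ be a compact arc whose endpoints are regular. If $\nu\cdot e>0$ on $\gamma$ for a fixed vector $e$, then $\gamma\subset\Gamma_{reg}$.
\end{prop}

\begin{proof}
We may take $e=e_2$. Then $\gamma$ is a graph $x_2=g(x_1)$ over an interval $[a_0,a_1]$, and $E=\{x_2>g\}$ in a neighborhood $O$ of $\gamma$. Let
$$R:=\{a_0\le x_1\le a_1,\ g<x_2\le g+\tau\},$$
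with $\tau$ so small that $R\Subset O$, and that $w_e\ge c>0$ on the vertical sides of $R$ for all $e$ near $e_2$.

\smallskip
{\it Step 1. Monotonicity.} By \eqref{levels} there are noncritical values $z_j\downarrow0$ for which $w\Delta w$ is bounded in $L^2(\{w=z_j\}\cap O)$. The tangents of these level curves are uniformly $C^{1/2}$ in arc length, and the curves approach $\Gamma$. Hence their tangent lines in $R$ converge uniformly to those of $\gamma$.

For large $j$, each component of $\{w=z_j\}\cap R$ is therefore a graph over $[a_0,a_1]$. Since $w$ increases on the sides of $R$, there is exactly one such graph, and $u_e>0$ on it for all $e$ in a fixed neighborhood of $e_2$. By (P2), $u_e>0$ also between any two of these graphs.

Thus, for a small $z_0<1$, the hodograph transform $X(x_1,z)$ is smooth in $D:=[a_0,a_1]\times(0,z_0]$, and $|X_1|\le C$. Put $Y:=X_z$ and $h:=1/Y=w_2$. Then $0<h\le C$ in $D$, and $h\ge c_0>0$ on the top and the sides of $D$. The equation $\cF[X]=0$ becomes
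\begin{equation}\label{E0}
(W^{-3/2}+zh)X_{11}+2zX_1h_1-Wh(zh)_z+f=0.
\end{equation}

\smallskip
{\it Step 2. Non-degeneracy.} We claim that $h\ge c$ in $D$. Differentiating \eqref{E0} in $z$ gives
\begin{equation}\label{E1}
\begin{aligned}
0={}&(W^{-3/2}+zh)Y_{11}+2X_1(zh)_{1z}-W\big(h(zh)_z\big)_z\\
&+X_{11}\big((zh)_z-3W^{-5/2}X_1Y_1\big)+2zY_1h_1-2X_1Y_1h(zh)_z.
\end{aligned}
\end{equation}
This is an elliptic equation for $Y$, since its principal part is
$$(W^{-3/2}+zh)Y_{11}-2zX_1h^2Y_{1z}+Wzh^3Y_{zz}.$$
Let $\omega(x_1):=2-\exp(N(x_1-a_1))\in[1,2]$, with $N\ge1$, and let $0<m<\min\{c_0,1/N\}$. Suppose that $\omega h<m$ somewhere. Then
$$\eps:=\sup_Dz^2(m^2-\omega^2h^2)>0$$
is attained at an interior point. There $\omega/\varphi$ touches $Y$ from above, where
$$\varphi(z):=\sqrt{m^2-\eps z^{-2}},\qquad0<\varphi\le m,\qquad\varphi\,(z\varphi)_z=m^2.$$
At this point $h(zh)_z=m^2/\omega^2$ and $|h_1|\le mN\le1$. So \eqref{E0} gives $|X_{11}|\le C$, with $C$ independent of $N$ and $m$. We replace $Y$ by $\omega/\varphi$ and $h$ by $\varphi/\omega$ in \eqref{E1}, and multiply by $\varphi$. The third term vanishes, and we get
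\begin{align*}
0&\le(W^{-3/2}+zh)\omega''+X_{11}\Big(\frac{m^2}\omega-3W^{-5/2}X_1\omega'\Big)-\frac{4m^2X_1\omega'+2z\varphi\,\omega'^2}{\omega^2}\\
&\le(C-cN)|\omega'|+Cm^2,
\end{align*}
because $\omega''=-N|\omega'|$. This is false if we choose first $N$ large and then $m$ small. Hence $h\ge m/2$ in $D$.

\smallskip
{\it Step 3. Flatness.} Equation \eqref{E0} has the divergence form
$$\p_1\Big(\frac{X_1}{\sqrt W}+zhX_1\Big)-\frac1z\,\p_z\Big(\frac{z^2Wh^2}2\Big)+f=0.$$
Differentiating in $z$ we find
\begin{multline*}
\p_1\big((W^{-3/2}+zh)Y_1-zX_1h^2Y_z\big)\\+z^{-2}\p_z\big(z^3(Wh^3Y_z-X_1h^2Y_1)\big)=-\p_1(hX_1).
\end{multline*}
This time we set $z=|y|^2$ with $y\in\R^6$. In the variables $(x_1,y)$ the equation is
$$\dv(A\nabla Y)=-\p_1(hX_1),\qquad A=\begin{pmatrix}W^{-3/2}+zh&-\frac12X_1h^2\,y^T\\[2pt]-\frac12X_1h^2\,y&\frac14Wh^3I\end{pmatrix}.$$
By Step 2, $Y$ and $hX_1$ are bounded, and $A$ is uniformly elliptic for small $|y|$. The set $\{y=0\}$ has zero capacity, so the equation holds weakly across it. By the De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}, $Y$ is continuous up to $\{z=0\}$ for $a_0<x_1<a_1$.

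Thus there is a positive continuous function $\kappa$ on the interior of $\gamma$ such that
$$w(x)=(\kappa(x_0)+o(1))\dist(x,\Gamma)\qquad\mbox{as }x\to x_0,\ x\in E.$$
Let $\Gamma$ be twice differentiable at $x_0$, and take coordinates and $q$ as in Proposition \ref{ae}. Lemma \ref{visc}, applied to $(\kappa(x_0)\pm\eps)(x_2-q\pm\eps x_1^2)$, gives $H=f-\kappa^2$ at $x_0$. Since $\Gamma$ is $C^{1,1}$ and $\kappa$ is continuous, the open arc is $C^2$ and this identity holds at all its points. Then \eqref{flat} holds at each of them for small $r$, and Theorem \ref{T3} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By Proposition \ref{prop}, $\Gamma_{reg}$ meets each sufficiently short arc of $\Gamma$ in a connected set. So the components of $\Gamma\setminus\Gamma_{reg}$ form a locally finite family, and none of them is a single point. By Theorem \ref{T2} and Proposition \ref{ae}, $H=f$ a.e. on each of them. Hence they are circular arcs, or straight if $f=0$, and $\Gamma$ is analytic away from their endpoints.

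If a component is compact and contains no half circle, then $\nu\cdot e>0$ on it for some $e$. A slightly longer arc satisfies the hypotheses of Proposition \ref{prop}, a contradiction.
\end{proof}

\section{Convex pipes}

In this last section we prove Theorem \ref{T5}. We have $V\ge0$. If $\Omega$ lies in a strip $\{|x_2|<\ell\}$, comparison with the one-dimensional solution gives $V\le\int_{|x_2|}^\ell(fs-1)^+ds$. Using supporting lines we get $V\le C\dist(\cdot,\p\Omega)$. So $V$, extended by zero, is continuous in $\R^2$, and the plug is a compact subset of $\Omega$.

Let $u=\max V-V$. By Theorem \ref{T2} the plug has finitely many components, each with $C^{1,1}$ boundary. Let $K$ be one of them. It has no holes, since raising $V$ to its maximum in a hole would lower the energy. Thus $\p K$ is a Jordan curve.

\begin{lem}\label{convex}
The set $K$ is convex.
\end{lem}

\begin{proof}
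We use a nodal domain argument. For a unit vector $e$ and $\tau>0$, set $d(x):=V(x)-V(x+\tau e)$ and
\begin{align*}
A^+&:=\{d>0\}\cup\{x\in\Omega:\ x+\tau e\notin\Omega\},\\
A^-&:=\{d<0\}\cup\{x\notin\Omega:\ x+\tau e\in\Omega\}.
\end{align*}
These two sets are disjoint. The second set in the definition of $A^+$ is path connected, because $\Omega$ is convex. Every component of $\{d>0\}$ meets it, since otherwise that component would lie in $\Omega\cap(\Omega-\tau e)$ and contradict (P2). Hence $A^+$ is path connected, and so is $A^-$.

The angle $\theta$ of the outer normal $\nu$ increases by $2\pi$ along $\p K$. If $K$ is not convex, $\theta$ is not monotone, so on some arc it passes from slightly above a value $\theta_0$ to slightly below it. On the rest of $\p K$ it then takes the values $\theta_0+\pi/2$ and $\theta_0+3\pi/2$, in this order. Choose $e$ with $\nu\cdot e=\sin(\theta-\theta_0)$. We have found four points $p_1,\dots,p_4\in\p K$, in cyclic order, at which $\nu\cdot e$ has the signs $+,-,+,-$.

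Join $p_1$ to $p_3$ by an arc $\alpha$, and $p_2$ to $p_4$ by an arc $\beta$, both through the interior of $K$. We choose them so that they meet once, transversally, and end in segments parallel to $e$. Take $\tau$ small, and prolong $\beta$ at both ends by segments of length $\tau$ in the direction $-e$. Then $\alpha$ avoids $A^-$ and has its endpoints in $A^+$. Since $\beta+\tau e\subset K$, the arc $\beta$ avoids $A^+$ and has its endpoints in $A^-$.

We close $\alpha$ by a path in $A^+$ and $\beta$ by a path in $A^-$. This gives two closed plane curves that meet exactly once, transversally, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
In \eqref{per} take $t=0$, with $\zeta=1$ near $K$ and $\zeta=0$ near the other components of the plug. We obtain $\Per(K)\le f|K|$.

Suppose that some point of $\p K$ is not regular. By Theorem \ref{T4}, $\p K$ contains a half circle of radius $1/f$. By Lemma \ref{convex}, $K$ lies between the tangent lines at its endpoints, say $K\subset\{|x_2|\le1/f\}$. Then
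$$f|K|=\int_{\p K}fx_2\,\nu_2\,d\mathcal H^1<\Per(K),$$
a contradiction.
\end{proof}

\end{document}
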